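# The largest restricted order of a basis of order $h$ is $2^{\Theta(2^h)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Graham asked in 1980 whether the restricted order of an asymptotic basis, when it exists, is bounded in terms of its order $h$. We prove that it is at most $2^{2^{h+12}}$, and that for $h\ge7$ it can be at least $2^{2^{h-5}}$. The best previous lower bound was $2^{h-2}+h-1$. The same two bounds hold for the number of distinct summands needed to obtain a set with bounded gaps. This determines, up to a constant factor in the exponent, the growth of a function introduced by Hegyvári, Hennecart and Plagne.

## 1. Introduction

Let $\mathbb N=\{0,1,2,\dots\}$. Logarithms are to base 2. For a finite subset $B$ of an abelian group, $\sigma(B)$ denotes the sum of its elements. For a subset $A$ of an abelian group, let

- $S_h(A)$ be the set of sums of at most $h$ elements of $A$, with repetitions allowed;
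- $R_k(A)=\{\sigma(B):B\subseteq A,\ |B|\le k\}$;
- $\Sigma(A)=\bigcup_kR_k(A)$.

The empty sum is $0$. A set $A\subseteq\mathbb N$ is a *basis of order at most $h$* if $S_h(A)$ contains all large integers. Its *restricted order* is the least $k$, if there is one, such that $R_k(A)$ contains all large integers. The restricted order need not exist, as Bateman's example $\{1\}\cup h\mathbb N$ with $h\ge3$ shows.

Following Hegyvári, Hennecart and Plagne [9], we consider two extremal functions.

- $f(h)$ is the supremum of the restricted orders of those bases of order at most $h$ that have a restricted order.
- $k(h)$ is the supremum, over all bases $A$ of order at most $h$, of the least $k$ for which $R_k(A)$ has bounded gaps.

In [9], $k(h)$ is defined using sums of exactly $k$ distinct elements. This gives the same function, because a shorter sum can be padded with some of the $k$ smallest elements of $A$, which changes it by a bounded amount.

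Erdős and Graham [5] asked whether $f(h)$ is finite. The question is repeated in [9] and is part of Erdős Problem #338 [2]. The function $k(h)$ comes from a question of Burr and Erdős. The authors of [9] conjectured that it is finite and asked for its asymptotic behaviour.

### Previous results

Kelly [10] proved $f(2)\le4$, and Hennecart [7] proved $f(2)=4$. Hegyvári, Hennecart and Plagne proved in [8] that $R_h(A)$ has positive lower density when $A$ is a basis of order $h$. In [9] they proved $k(2)=2$ and
$$f(h),\ k(h)\ \ge\ 2^{h-2}+h-1\qquad(h\ge3).$$

Recently S.-Q. Chen, Yang and Zhao [3] proved that a basis $A$ has a restricted order if and only if $\Sigma(A)$ meets every residue class to every modulus. Their bound for the restricted order contains an ineffective constant depending on $A$, so it does not bound $f(h)$. They do not discuss $k(h)$. However, the proof of their Lemma 4, combined with a uniform density estimate such as Lemma 4 below, shows that $k(h)$ is finite, with $\log\log k(h)\le 2h+O(\log h)$.

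### New results

**Theorem 1.** *For every $h\ge1$ we have $f(h),k(h)\le 2^{2^{h+12}}$. For every $h\ge7$ we have $f(h),k(h)\ge 2^{2^{h-5}}$. In particular, $f(h)$ is always finite, and*
$$\log\log f(h)=h+O(1),\qquad \log\log k(h)=h+O(1).$$

The upper bounds follow from a uniform local-to-global principle, which needs only a density hypothesis and contains the criterion of [3].

**Theorem 2.** *Let $A\subseteq\mathbb N$ and $h\ge 1$, and suppose that $S_h(A)$ has lower asymptotic density at least $\beta>0$. Put $K=\lfloor(2/\beta)^{2^{h+12}}\rfloor$. For all sufficiently large $n$, the following are equivalent.*

1. *$n$ is a sum of at most $K$ distinct elements of $A$.*
2. *$n$ is a sum of distinct elements of $A$.*
3. *For every positive integer $d\le K$, $n$ is congruent modulo $d$ to an element of $\Sigma(A)$.*

We have not optimised the constants $5$ and $12$. We do not address the further question in Problem #338 of when the order and the restricted order coincide.

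### Method

The lower bound uses digit sets and a splitting step like those of Y.-G. Chen and Tang [4]. They work with Nathanson's sets $A(W)$ of integers whose binary digits lie in $W$ [11]. They bridge a gap in $W$ by splitting an unavailable term $2^f$ into $2^t$ copies of $2^{f-t}$. This is cheap when repetitions are allowed, but it is forbidden when the summands must be distinct.

In Section 2 we place digit blocks of roughly doubling lengths below such a gap. One splitting bridges the gap, while all the elements of all the blocks together are too small to do so. The example in [9] also rests on an obstruction of size. The doubling blocks are what make ours doubly exponential.

For the upper bound we find an integer $q$ that can be split into distinct elements of $A$ while avoiding any small set. We write $n$ as a sum of distinct elements plus a bounded number of copies of $q$, and split the copies one at a time. The main work is to cover residues modulo $q$ economically. For this we use a weighted form of the growth argument of Erdős–Heilbronn [6] and Olson [13]. Integers with many disjoint representations, and the choice of a number of summands by a sequence of density thresholds, also appear in [3].

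## 2. The lower bound

For a finite set $W\subseteq\mathbb N$, let $A(W)$ be the set of numbers $\sum_{w\in F}2^w$ with $\emptyset\ne F\subseteq W$. Intervals below are intervals of integers.

**Proposition 3.** *For $h\ge7$ there is a set $A\subseteq\mathbb N$ such that:*

1. *$A\setminus F$ is a basis of order at most $h$ for every finite set $F$;*
2. *$A$ contains arbitrarily long intervals;*
3. *$R_k(A)$ has unbounded gaps for every integer $k<2^{2^{h-5}+h-7}$.*

*Proof.* Put $s=h-5$, $e_j=2^j+j+2$ for $0\le j\le s$, and $e=e_s$. Then
$$e_0=3,\qquad e_{j+1}-2e_j=-j-1 .$$
Let $M$ be the set of positive multiples of $3e$. For $m\in M$ define
$$W_{m,j}=[m-e_{j+1},\,m-e_j)\quad(0\le j<s),\qquad I_m=[2^{m-e+1},2^m),$$
$$C_m=\{2^{m-3},2^{m-2}\}\cup\bigcup_{j=0}^{s-1}A(W_{m,j}).$$
Let
$$A=\Big(\mathbb N\setminus\bigcup_{m\in M}I_m\Big)\cup\bigcup_{m\in M}C_m .$$
Property 2 is clear.

To prove property 1, let $n\in I_m$. Write $n=a_0+n'$, where $a_0\in[2^{m-e},2^{m-e+1})\subseteq A$ and $n'\in[0,2^m)$ is a multiple of $2^{m-e}$. The binary digits of $n'$ in each block $W_{m,j}$ contribute either $0$ or one element of $A$. The remaining possible digits are $2^{m-3}$, $2^{m-2}$ and $2^{m-1}$. The first two lie in $A$, and we split the third as $2^{m-2}+2^{m-2}$. So $n$ is a sum of at most $1+s+4=h$ elements of $A$, each at least $2^{m-e}$. This proves property 1.

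For property 3, note that
$$A(W_{m,j})=\{c\,2^{m-e_{j+1}}:1\le c<2^{e_{j+1}-e_j}\}.$$
Hence
$$\sigma(A(W_{m,j}))<2^{m+e_{j+1}-2e_j-1}=2^{m-j-2},$$
and $\sigma(C_m)<(\tfrac38+\tfrac12)2^m=\tfrac78\,2^m$.

Every element of $A$ below $2^m$ either lies in $C_m$ or is less than $2^{m-e+1}$. So if $k\le2^{e-4}-1$, every element of $R_k(A)$ below $2^m$ is less than
$$\tfrac78\,2^m+k\,2^{m-e+1}\le 2^m-2^{m-e+1}.$$
Thus $R_k(A)$ has unbounded gaps. Finally, $e-4=2^{h-5}+h-7$. ∎

*Remark.* To make the order exactly $h$, also delete $(y,hy]$ for each $y=2^{m+1}$ with $m\in M$. Every deleted integer is a sum of at most $h$ elements of $[y/2,y]$, and $hy$ needs $h$ summands. Properties 1–3 are preserved.

## 3. Parameters and a counting lemma

Fix an integer $h\ge1$ and a real number $u_0\ge2^{1000}$. Define
$$u_{j+1}=u_j^2(\log u_j)^{10},\qquad U=u_h,\qquad L=\log U .$$
Writing $\ell_j=\log u_j$, we have $2^j\ell_0\le\ell_j\le2^{j+1}\ell_0$. The first inequality is clear. The second follows by induction from
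$$2^{-j}\ell_j=\ell_0+10\sum_{i<j}2^{-i-1}\log\ell_i\le\ell_0+20+10\log\ell_0\le2\ell_0 .$$
Consequently
$$u_0^{2^h}\le U\le u_0^{2^{h+1}},\qquad L\ge\max(2000,h),\qquad L^{10}\le\sqrt U. \tag{1}$$
We use (1) without comment in numerical estimates.

The next lemma is a finite form of the density theorem of [8]. Its proof uses lexicographically least representations, as in [12].

**Lemma 4.** *If $X$ is a finite subset of an abelian group, then $|R_h(X)|\ge2^{-h}|S_h(X)|$.*

*Proof.* Order the vectors $v\in\mathbb N^X$ first by $|v|=\sum_a v_a$ and then lexicographically. This is a translation-invariant well-order. Call $v$ *canonical* if it is the least vector with its value of $\sum_a v_aa$.

If $v$ is canonical and $v'\le v$ coordinatewise, then $v'$ is canonical. Otherwise we could replace $v'$ inside $v$ by an earlier vector with the same sum.

Each element of $S_h(X)$ has a canonical vector $v$, and $|v|\le h$. The indicator vector of the support of $v$ is canonical, so it is determined by its sum, which lies in $R_h(X)$. Hence at most $|R_h(X)|$ supports occur. A given support of size $i$ belongs to exactly $\binom hi\le2^h$ vectors with $|v|\le h$. ∎

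## 4. A weight function

In Sections 4 and 5, $G$ is a finite abelian group and $X\subseteq G$, with
$$|G|>U,\qquad |S_h(X)|\ge|G|/u_0. \tag{2}$$
For a function $p:X\to[0,\infty)$, write $p(F)=\sum_{a\in F}p(a)$. The *weight* of an expression $\pm a_1\pm\dots\pm a_r$ is $p(a_1)+\dots+p(a_r)$, counted with multiplicity.

**Lemma 5.** *Assume (2). There are a real number $u\in[u_0,\sqrt U]$ and a function $p:X\to[0,\varepsilon]$, where $\ell=\log u$ and $\varepsilon=1/(u\ell^8)$, such that the following hold for every $F\subseteq X$ with $p(F)\le1/4$.*

*(a) At least $|G|/(2u)$ elements of $G$ are sums of at most $h$ elements of $X\setminus F$ with weight at most $\varepsilon$.*

*(b) For every integer $t\ge\ell$, at least $2^{-t^3}|G|$ elements of $G$ are sums of at most $h$ elements of $X\setminus F$ with weight at most $2^{-t}$.*

*Repetitions are allowed in these sums.*

*Proof.* Let $j\in[0,h]$ be the largest index with $|S_{h-j}(X)|\ge|G|/u_j$. By (2), $j$ exists and $j<h$. Put $r=h-j$, $u=u_j$ and $v=u\ell^{10}$. Then $u\le\sqrt U$, and $u_{j+i}\ge u\,v^{2^{i-1}}$ for $i\ge1$.

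For each element of $S_r(X)$, fix a representation with at most $r$ terms. Choose one of these representations uniformly at random. Let $p(a)$ be the expected number of occurrences of $a$. For $Y\subseteq X$, let $\nu_Y$ be the number of terms lying in $Y$, so that $\mathbb E\nu_Y=p(Y)$.

If $\nu_Y\ge i$, where $1\le i\le r$, then the represented element is the sum of $i$ elements of $Y$ and an element of $S_{r-i}(X)$. By the maximality of $j$,
$$\mathbb P(\nu_Y\ge i)\le|Y|^i\,\frac{|S_{r-i}(X)|}{|S_r(X)|}\le|Y|^i\frac{u}{u_{j+i}}\le|Y|^i\,v^{-2^{i-1}}. \tag{3}$$
Summing (3) over $i$ with $Y=\{a\}$ gives $p(a)\le2/v\le\varepsilon$.

Now let $Y$ be any nonempty subset of $X$. For $i>\log|Y|$, the right side of (3) is at most $2^{i^2}8^{-2^{i-1}}\le2^{-i}$. Therefore
$$p(Y)\le\log|Y|+1\le2\sqrt{|Y|}. \tag{4}$$

For an integer $t\ge3$, let $Y_t=\{a:p(a)>2^{-t}\}$. Since $2^{-t}|Y_t|\le p(Y_t)$, (4) gives
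$$|Y_t|\le2^{2t+2},\qquad p(Y_t)\le2t+3\le3t .$$
The expected total weight of the terms outside $Y_t$ is
$$\sum_{a\notin Y_t}p(a)^2\le\sum_{i\ge t}2^{-i}p(Y_{i+1}\setminus Y_i)\le3\sum_{i\ge t}(i+1)2^{-i}\le10t\,2^{-t}.$$

By Markov's inequality, the three conditions
$$\nu_F=0,\qquad\nu_{Y_t}\le24t,\qquad\text{the terms outside }Y_t\text{ have total weight at most }80t\,2^{-t} \tag{5}$$
fail with probabilities at most $1/4$, $1/8$ and $1/8$. So at least $|G|/(2u)$ of the fixed representations satisfy all three.

For (a), take $t=\lfloor\log(v/2)\rfloor$. Then $Y_t=\emptyset$, $t\le2\ell$ and $2^{-t}\le4/v$. Hence $80t\,2^{-t}\le640/(u\ell^9)\le\varepsilon$.

For (b), apply (5) with $2t$ in place of $t$. The terms outside $Y_{2t}$ have total weight at most $160t\,4^{-t}\le2^{-t}$. The sum of the terms inside $Y_{2t}$ takes at most $(|Y_{2t}|+1)^{48t}\le2^{48t(4t+3)}$ values. So the sum of the terms outside $Y_{2t}$ takes at least
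$$\frac{|G|}{2u}\,2^{-48t(4t+3)}\ge2^{-t^3}|G|$$
values, where we used $t\ge\ell\ge1000$. ∎

## 5. Covering a subgroup with distinct summands

**Proposition 6.** *Assume (2). There is a subgroup $H\le G$ of index at most $U$ such that $R_{3U}(X\cap H)=H$.*

*Proof.* Take $u,\ell,\varepsilon,p$ from Lemma 5, and put
$$\gamma=\ell^{-2},\qquad N=6uh\le U .$$

**Step 1: choice of $H$.** Call a subgroup $H$ *admissible* if
$$[G:H]\le2u\quad\text{and}\quad p(X\setminus H)\le\gamma\log[G:H].$$
The group $G$ is admissible. Fix a minimal admissible subgroup $H$, and put $X'=X\cap H$.

Let $F\subseteq X'$ with $p(F)\le\gamma$, and put $Z=X'\setminus F$. Then
$$p(X\setminus Z)\le\gamma(\log[G:H]+1)\le\gamma(\ell+2)\le1/4. \tag{6}$$
So both parts of Lemma 5 apply to sums of elements of $Z$.

By part (a), the subgroup generated by $Z$ has index at most $2u$ in $G$. If it were a proper subgroup of $H$, the first inequality in (6) would make it admissible. Hence $Z$ generates $H$.

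Let $V$ be the set of signed sums of at most $h$ elements of $Z$ with weight at most $\varepsilon$. Then $V=-V$, $Z\cup\{0\}\subseteq V$, and $|V|\ge|H|/(2u)$. The Cayley graph of $H$ with respect to $V$ is therefore connected. If $g_0,\dots,g_b$ is a shortest path between two vertices, the sets $g_0+V,\ g_3+V,\ g_6+V,\dots$ are pairwise disjoint, so $b\le6u$. Since $6u\varepsilon\le\ell^{-7}$, we conclude:

$(*)$ *Every element of $H$ is a signed sum of at most $N$ elements of $Z$ with weight at most $\ell^{-7}$.*

**Step 2: an element that expands a given set.** Say that a nonempty set $T\subseteq H$ has *level* $i\in\mathbb N$ if $2^{-i-1}|H|<|T|\le2^{-i}|H|$. Put
$$\rho_i=\begin{cases}\ell^{-7}&\text{if }i\le\ell^4,\\ i^{-2}&\text{if }i>\ell^4,\end{cases}\qquad\text{so that}\qquad\sum_{i\ge0}\rho_i\le2\ell^{-3}.$$

*Claim A. Let $F\subseteq X'$ with $p(F)\le\gamma$. Let $T\subseteq H$ have level $i$, with $|T|\le\frac34|H|$. Then some $a\in X'\setminus F$ satisfies*
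$$|(T+a)\setminus T|\ge\frac{|T|}8\Big(\frac1N+\frac{p(a)}{\rho_i}\Big). \tag{7}$$

To prove this, we first find $Q\subseteq H$ with $|Q|\ge\frac43|T|$, all of whose elements are signed sums of at most $N$ elements of $X'\setminus F$ with weight at most $\rho_i$.

If $i\le\ell^4$, take $Q=H$, by $(*)$. If $i>\ell^4$, put $t=\lceil i^{1/4}\rceil\ge\ell$. Then $t^3\le i-1$ and $2^{-t}\le t^{-8}\le\rho_i$. So Lemma 5(b) supplies such a set $Q$, with $|Q|\ge2^{1-i}|G|\ge2|T|$.

Let $\lambda(g)=|(T+g)\setminus T|=\frac12|(T+g)\,\triangle\,T|$. This function is even and subadditive. Since $\sum_{g\in H}|(T+g)\cap T|=|T|^2$, some $g\in Q$ has $|(T+g)\cap T|\le\frac34|T|$. In particular $g\ne 0$. Write $g=\pm a_1\pm\dots\pm a_b$ as in the definition of $Q$. Then
$$\sum_{c=1}^b\lambda(a_c)\ge\lambda(g)\ge\frac{|T|}4\ge\sum_{c=1}^b\frac{|T|}8\Big(\frac1N+\frac{p(a_c)}{\rho_i}\Big).$$
Hence some $a_c$ satisfies (7), proving Claim A.

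**Step 3: covering three quarters of $H$.**

*Claim B. Let $E\subseteq X'$ with $p(E)\le2\gamma/3$. There exist*

- *a set $T\subseteq H$ with $|T|>\frac34|H|$;*
- *sets $B_g\subseteq X'\setminus E$, for $g\in T$, with $\sigma(B_g)=g$ and $|B_g|\le U$;*
- *a set $E'\subseteq X'$ with $p(E')\le\gamma/3$, such that each $a\notin E'$ lies in at most $|H|/(20U)$ of the sets $B_g$.*

To prove this, put $t=\lceil2L\rceil$ and $X_0=\{a\in X'\setminus E:p(a)\le U^{-2}\}$. By (6), Lemma 5(b) and Lemma 4,
$$|R_h(X_0)|\ge2^{-h-t^3}|G|.$$
Start with $T=R_h(X_0)$ and $J=\emptyset$. For each $g\in T$, choose $B_g\subseteq X_0$ with $\sigma(B_g)=g$ and $|B_g|\le h$.

We shall enlarge $T$ and $J\subseteq X'$, preserving the following property for all $g\in T$:
$$B_g\subseteq X'\setminus E,\qquad\sigma(B_g)=g,\qquad B_g\setminus J\subseteq X_0,\qquad|B_g\setminus J|\le h. \tag{8}$$
At any stage, let $P$ be the set of $a\in X'\setminus J$ that lie in more than $|T|/(20U)$ of the sets $B_g$. By (8),
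$$p(P)\,\frac{|T|}{20U}\le\sum_{g\in T}p(B_g\setminus J)\le|T|\,hU^{-2}.$$
Hence $p(P)\le20h/U\le\gamma/6$.

As long as $|T|\le\frac34|H|$ and $p(J)\le\gamma/6$, perform the following step. Let $i$ be the level of $T$. Apply Claim A with $F=E\cup J\cup P$ to obtain an element $a$. For every $g$ in the current set $T$ with $g+a\notin T$ and $a\notin B_g$, adjoin $g+a$ to $T$ and set $B_{g+a}=B_g\cup\{a\}$. Then adjoin $a$ to $J$. This preserves (8).

To measure the growth in this step, put
$$\xi=\frac1{16}\Big(\frac1N+\frac{p(a)}{\rho_i}\Big).$$
By (7), at least $2\xi|T|$ elements $g\in T$ have $g+a\notin T$. In particular $\xi\le1/2$. Since $a\notin J\cup P$ before the step, at most $|T|/(20U)\le\xi|T|$ of these elements have $a\in B_g$. So the step multiplies $|T|$ by at least $1+\xi$.

Consider the steps that begin at a given level $i$. Those before the last one together multiply $|T|$ by less than $2$, so their values of $\xi$ sum to less than $1$. Including the last one, the sum is less than $3/2$. Thus at most $24N$ steps begin at level $i$, and they add at most $24\rho_i$ to $p(J)$.

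At most $h+t^3+1\le10L^3$ levels occur. Therefore, after every step,
$$p(J)\le48\ell^{-3}\le\gamma/6,\qquad|J|\le240NL^3\le L^5\sqrt U\le U-h .$$
So the process terminates, and it does so because $|T|>\frac34|H|$. At that point $|B_g|\le|J|+h\le U$ for all $g\in T$, and $E'=J\cup P$ has the required properties. This proves Claim B.

**Step 4: covering $H$.** Apply Claim B three times, obtaining $T_i$, $(B^i_g)_{g\in T_i}$ and $E_i'$ for $i=1,2,3$. Use $E=\emptyset$ the first time, $E=E_1'$ the second time, and $E=E_1'\cup E_2'$ the third time.

Fix $g\in H$. Choose $(g_1,g_2,g_3)\in H^3$ uniformly at random subject to $g_1+g_2+g_3=g$. The $g_i$ are uniform on $H$ and pairwise independent. Each event $g_i\notin T_i$ has probability less than $1/4$.

Let $i<j$, and condition on a value $g_j\in T_j$. The set $B^j_{g_j}$ has at most $U$ elements, and none of them lies in $E_i'$. So the probability that $g_i\in T_i$ and $B^i_{g_i}$ meets $B^j_{g_j}$ is at most $U/(20U)=1/20$.

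Since $\frac34+\frac3{20}<1$, there is a choice for which the three sets $B^i_{g_i}$ are defined and pairwise disjoint. Their union lies in $X'$, has at most $3U$ elements, and has sum $g$. Finally, $[G:H]\le2u\le U$. ∎

## 6. Two lemmas on sets of integers

In this section $A$ is a set of positive integers such that
$$|S_h(A)\cap[0,x)|\ge x/u_0\quad\text{for all large integers }x. \tag{9}$$
For large $x$, the set $X=A\cap[1,x)$, viewed inside $G=\mathbb Z/x\mathbb Z$, then satisfies (2).

The first lemma shows that the obstruction of Section 2 disappears once $3U$ summands are allowed.

**Lemma 7.** *For every large integer $x$ there is a set $D\subseteq A\cap[x/U,x)$ with $|D|\le3U$ and $\sigma(D)\ge2x$.*

*Proof.* Apply Lemma 5 to $X=A\cap[1,x)$ in $\mathbb Z/x\mathbb Z$. Put
$$F=\{a\in X:\ a\ge8x\,p(a)\text{ and }a\ge x/U\}.$$
Suppose that $p(F)\le1/4$. Every $a\in X\setminus F$ satisfies $a\le8x\,p(a)+x/U$. So the sums in Lemma 5(a), computed in $\mathbb Z$, lie in $[0,\,8x\varepsilon+hx/U]$. The number of integers in this interval is at most
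$$x\big(8\varepsilon+(h+1)/U\big)<x/(2u),$$
which contradicts Lemma 5(a).

Hence $p(F)>1/4$, and so $\sigma(F)>2x$ in $\mathbb Z$. Let $D$ be a minimal subset of $F$ with $\sigma(D)\ge2x$. Its elements are at least $x/U$, so $|D|\le2U+1\le 3U$. ∎

The second lemma provides the integer that we shall split.

**Lemma 8.** *For every large integer $x$ there is an integer $q$ with $xU^{-9h}\le q\le Ux$ such that $q\in R_{2h}(A\setminus E)$ for every set $E$ with $|E|\le U^2$.*

*Proof.* We use a standard observation from the theory of sunflowers (compare [1]). Let $\mathcal B$ be a nonempty finite family of sets of size at most $r$, and let $\kappa\ge1$. Write $n(C)$ for the number of members of $\mathcal B$ containing $C$, and choose $C$ to maximise $\kappa^{|C|}n(C)$. Then $|C|\le r$, and
$$n(C)\ge\kappa^{-r}|\mathcal B|,\qquad n(C\cup\{a\})\le n(C)/\kappa\quad(a\notin C). \tag{10}$$

Let $X=A\cap[1,x)\subseteq\mathbb Z$. By (9) and Lemma 4, there is a family of at least $2^{-h}x/u_0$ subsets of $X$, each of size at most $h$, with distinct sums. Apply (10) with $\kappa=2h$. Keep the members containing $C$, and delete $C$ from each. We obtain
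$$n_1\ge\frac{x}{u_0(4h)^h}\ge\frac xU$$
sets with distinct sums, such that every integer lies in at most $n_1/(2h)$ of them.

Each of these sets meets at most $n_1/2$ of them. So there are at least $n_1^2/2$ ordered pairs $(B,B')$ of disjoint sets in the family. We always have $\sigma(B)+\sigma(B')\in[0,2hx)$. Hence at least $x/(4hU^2)$ of the pairs have the same total sum. Among these, a pair is determined by $\sigma(B)$.

Encode each of these pairs as $(B\times\{1\})\cup(B'\times\{2\})$. Apply (10) with $r=2h$ and $\kappa=U^3$. Again keep the members containing the resulting set $C$, and delete $C$ from each. This leaves
$$n_2\ge\frac{x}{4hU^{6h+2}}\ge2xU^{-9h}$$
pairs $(B,B')$ of disjoint subsets of $X$, each subset of size at most $h$, such that:

- all the pairs have the same total sum $q$, and $q\le2hx\le Ux$;
- the sums $\sigma(B)$ are distinct;
- every integer lies in $B\cup B'$ for at most $2n_2/U^3$ of the pairs.

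The first two properties give $q\ge n_2-1\ge xU^{-9h}$ for large $x$. By the third, a set $E$ with $|E|\le U^2$ meets at most $2n_2/U<n_2$ of the pairs. Any other pair shows that $q\in R_{2h}(A\setminus E)$. ∎

## 7. Proofs of the theorems

### Proof of Theorem 2

Only the implication $3\Rightarrow1$ needs proof. We may assume $0\notin A$. Take $u_0=(2/\beta)^{1000}$. Then (9) holds, and by (1),
$$U^2\le u_0^{2^{h+2}}\le(2/\beta)^{2^{h+12}}.$$
It therefore suffices to show that every large $n$ satisfying condition 3 lies in $R_{U^2}(A)$.

Fix a finite set $A_0\subseteq A$ such that $\Sigma(A_0)$ and $\Sigma(A)$ have the same image modulo $d$ for every $d\le U$.

Apply Lemma 8 with $x=\lfloor n/U^3\rfloor$. The resulting integer $q$ satisfies
$$nU^{-13h}\le q\le n/U^2 .$$
In particular $q\to\infty$ as $n\to\infty$. So we may assume that:

- $q>U$ and $q>\sigma(A_0)$;
- (9) and Lemma 7 hold for all integers $x\ge q$;
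- for every $d\le U$, each $a\in A$ with $a\ge q$ is congruent modulo $d$ to infinitely many elements of $A$.

**Step 1: approximate $n$ using elements that are at least $q$.** Put $z=\lceil Uq\rceil$. Let $I$ be the least nonnegative integer with $2^Iz\ge n$, so that $I\le13hL+1$. For $0\le i\le I$, let $D_i$ be given by Lemma 7 with $x=2^iz$, and put $D=\bigcup_iD_i$. Then
$$\min D\ge q,\qquad\sigma(D)\ge2n,\qquad|D|\le3U(13hL+2)\le U^2/2 .$$

Every $a\in D$ satisfies
$$a\le z+\sigma(\{b\in D:b<a\}). \tag{11}$$
This is clear if $a\le z$. Otherwise $2^iz<a\le2^{i+1}z$ for some $0\le i<I$. Then all elements of $D_i$ are less than $a$, and $\sigma(D_i)\ge2^{i+1}z\ge a$.

Adjoin the elements of $D$ in increasing order. By (11) and induction, consecutive elements of $\Sigma(D)$ differ by at most $z$. Since $0\le n-4Uq\le\sigma(D)$ and $z\le2Uq$, there is $D'\subseteq D$ such that
$$m:=n-\sigma(D')\quad\text{satisfies}\quad 4Uq\le m\le 6Uq.$$

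**Step 2: correct the residue modulo $q$.** Apply Proposition 6 to $A\cap[1,q)$ in $\mathbb Z/q\mathbb Z$. The resulting subgroup is $d\mathbb Z/q\mathbb Z$ for some divisor $d\le U$ of $q$.

Let $\Omega$ be the image of $\Sigma(A)$ in $\mathbb Z/d\mathbb Z$. Each $a\in D'$ is congruent modulo $d$ to infinitely many elements of $A$, so $\Omega+a\subseteq\Omega$. As $\Omega$ is finite, $\Omega+a=\Omega$. By condition 3, the class of $n$ lies in $\Omega$. Hence so does the class of $m$.

Choose a minimal set $E\subseteq A_0$ with $\sigma(E)\equiv m\pmod d$. No nonempty subset of $E$ has sum divisible by $d$. Thus no element of $E$ is divisible by $d$, and $|E|<d$ by the pigeonhole principle applied to partial sums.

Since $d$ divides $m-\sigma(E)$, Proposition 6 gives a set $B\subseteq A\cap[1,q)\cap d\mathbb Z$ with $|B|\le3U$ and
$$\sigma(B)\equiv m-\sigma(E)\pmod q .$$
The sets $E$ and $B$ are disjoint, by divisibility by $d$. Both are disjoint from $D'$, because their elements are less than $q$. Also $0\le\sigma(E)+\sigma(B)\le q+3Uq\le m$. Therefore
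$$n=\sigma(D'\cup E\cup B)+cq$$
for some integer $c$ with $0\le c\le6U$.

**Step 3: split the copies of $q$.** Replace the $c$ copies of $q$, one at a time, by sums of at most $2h$ distinct elements of $A$ that have not yet been used. Lemma 8 permits this, because the number of elements used never exceeds
$$U^2/2+U+3U+12hU\le U^2 .$$
Hence $n\in R_{U^2}(A)$. ∎

### Proof of Theorem 1

Let $A$ be a basis of order at most $h$. Apply Theorem 2 with $\beta=1$, so that $K=2^{2^{h+12}}$.

If $A$ has a restricted order, then every large integer satisfies condition 2, and so lies in $R_K(A)$. Thus $f(h)\le K$.

Whether or not $A$ has a restricted order, every multiple of $K!$ satisfies condition 3, because $0\in\Sigma(A)$. So $R_K(A)$ contains all large multiples of $K!$ and has bounded gaps. Thus $k(h)\le K$.

Now let $h\ge7$, and let $A$ be the basis of Proposition 3. It contains arbitrarily long intervals, so every integer satisfies condition 3. By Theorem 2, $A$ has a restricted order. But $R_k(A)$ has unbounded gaps whenever $k<2^{2^{h-5}}$. Hence $f(h),k(h)\ge2^{2^{h-5}}$. ∎
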